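\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\oF}{\overline{F}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Greek letter elements and iterated divided congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the f-invariant to an injective homomorphism on every line of the
Adams--Novikov spectral sequence and compute it on the Greek letter elements, at all
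heights and all primes. Outside any fixed $p$-adic neighbourhood of zero, there are only
$O(LX^{\eps})$ degrees up to $X$ in which an element with poles of order at most $L$ has
trivial invariant. This is optimal up to the factor $X^\eps$, and it leads to the same
estimate for periodic families in the stable stems.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix a prime $p$. Each of the first three lines of the Adams--Novikov spectral sequence
(ANSS)
\[ E_2^{s,t}=\Ext^{s,t}_{\BP_*\BP}(\BP_*,\BP_*)\Rightarrow \pi_{t-s}(S^0)_{(p)} \]
carries an invariant of an arithmetic nature: the degree, the e-invariant, and the
f-invariant of G.~Laures \cite{L1}, which embeds the $2$-line into a group built from
divided congruences of modular forms. J.~Hornbostel and N.~Naumann \cite{HN} evaluated the
f-invariant on two families of $\beta$-elements. For $t$ prime to $p$ they found
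\[ f(\beta_t)=b^t-(T^p-T+b)^t, \]
where $T$ is an Artin--Schreier generator in the Igusa tower and $b$ is a constant. The
other $\beta$-elements were treated by M.~Behrens and G.~Laures \cite{BL} for $p\ge5$ and
by H.~von Bodecker \cite{vB} for $p=2$. See \cite{La} and \cite{On} for explicit modular
forms.

On the $n$-line, the place of the $\beta_t$ is taken by the Greek letter elements
$\alpha^{(n)}_t$. The purpose of this paper is to carry the above computation over to
them. For every $n\ge2$ we construct an injective homomorphism $f_n$ from the $n$-line to
a group of iterated divided congruences, and we show that for all $t\geq1$
\[ f_n(\alpha_t^{(n)})=\frac1p\left((aT^{p^{n-1}}-a^pT+b)^t-b^t\right)y_{n-1}\cdots y_1. \]
Here $a$, $b$ and the $y_i$ are coefficients of theories of height less than $n$. There is
a similar formula for the divided elements.

Once $f_n$ is in place this formula is formal. The difficulty is to decide when its right
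hand side is non-zero. For $n=2$ one reads this off from the known structure of the
$2$-line. H.~Miller, D.~Ravenel and W.~S.~Wilson \cite{MRW} proved that $\gamma_t\neq0$ at
odd primes, and for $n\ge4$ M.~Tanabe \cite{T} obtained non-triviality under restrictions
on $p$ and $t$. Our main estimate holds for all $p$ and $n$, and it is uniform in the
denominators. Consider all Greek letter elements defined by non-zero invariant fractions
$\xi/p^{c_0}v_1^{c_1}\cdots v_{n-1}^{c_{n-1}}$ with $c_1,\dots,c_{n-1}\le L$. Fix $\nu\ge1$
and $\eps>0$. Then the number of $k\le X$ with $p^\nu\nmid k$ for which one of these
elements of internal degree $2k$ has trivial invariant is
\[ O(LX^{\eps}). \]
For $n\ge3$ the factor $L$ cannot be improved. In particular, only $O(X^\eps)$ of the
$\alpha_t^{(n)}$ with $t\le X$ and $t\not\equiv n-1$ mod $p$ can vanish. We also show that
the periodic family in $\pi_*(S^0)$ defined by a generalised Moore spectrum and a suitable
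iterate of its self map has only $O(X^\eps)$ zeros among its first $X$ members.

This falls short of the statement one would like best, namely that $\alpha^{(n)}_t\ne0$ for
all $t$ and $n$ at every odd prime. We neither prove nor disprove it. (At $p=2$ one has
$\beta_1=0$.) If the condition $p^\nu\nmid k$ is dropped, we only bound the number of
vanishing $\alpha^{(n)}_t$ by $O(X^{1-\delta})$ for some $\delta>0$. The sections are
organised as follows.

In section \ref{construction}, we recall the Greek letter construction, give the example
which shows that the main estimate is sharp (Example \ref{sharp}) and define $f_n$
(Proposition \ref{fn}). The definition iterates a resolution used by Laures in \cite{L2}.

In section \ref{estimates}, we prove that in most degrees the lines below the $n$-th are
invisible at height $n$ (Theorem \ref{vanishing}). The basic step is a count of long
$v_h$-towers. The exponent $\eps$ arises because this count can be made separately on each
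block of $p$-adic digits of the degree.

In section \ref{results}, we compute $f_n$ on the Greek letter elements (Theorem
\ref{formula}), prove the main estimate (Theorem \ref{main}) and pass to stable homotopy
(Theorem \ref{boundary} and Corollary \ref{families}).

\section{The construction of the higher f-invariants}\label{construction}

Section \ref{greek} fixes the notation for Greek letter elements. In section \ref{iterated}
we define iterated divided congruences and the invariant $f_n$. Throughout, $n\ge2$.

\subsection{Greek letter elements}\label{greek}

General references are \cite{MRW} and \cite{R}. Put $(A,\Gamma):=(\BP_*,\BP_*\BP)$,
$v_0:=p$ and $I_m:=(v_0,\dots,v_{m-1})$. The \emph{weight} $|x|$ of an element $x$ is half
its degree, so $|v_i|=e_i:=p^i-1$. We write $\HH^s(M)_k:=\Ext^{s,2k}_\Gamma(A,M)$ and omit
suspensions from the notation. One has $\eta_R(v_m)\equiv v_m$ mod $I_m$, and for $m\ge2$
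\cite[Section 4.3]{R}
\begin{equation}\label{right}
\eta_R(v_m)\equiv v_m+v_{m-1}t_1^{p^{m-1}}-v_{m-1}^pt_1\mod I_{m-1}.
\end{equation}
By the binomial theorem, a congruence $x\equiv y$ mod $I_m$ in a commutative $A$-algebra
implies
\begin{equation}\label{power}
x^{p^{r+c-1}}\equiv y^{p^{r+c-1}}\mod (p^c,v_1^{p^r},\dots,v_{m-1}^{p^r}).
\end{equation}

Let $J=(v_0^{c_0},\dots,v_{n-1}^{c_{n-1}})$, and let $J_i$ consist of its first $i$ terms.
We call $J$ an \emph{invariant sequence} if each $v_i^{c_i}$ is invariant mod $J_i$, and we
put $|J|:=\sum c_ie_i$. The connecting maps of the sequences
\begin{equation}\label{ses}
0\longrightarrow A/J_i\xrightarrow{\ v_i^{c_i}\ }A/J_i\longrightarrow A/J_{i+1}
\longrightarrow0
\end{equation}
compose to the Greek letter map $\eta:\HH^0(A/J)_{k+|J|}\to\HH^n(A)_k$. For $J=I_n$ one
sets $\alpha_t^{(n)}:=\eta(v_n^t)$.

Division by $v_0^{c_0}\cdots v_{n-1}^{c_{n-1}}$ identifies $A/J$ with the subcomodule of
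$N^n:=A/(v_0^\infty,\dots,v_{n-1}^\infty)$ annihilated by $J$. The maps $\eta$ assemble to
$\eta:\HH^0(N^n)_k\to\HH^n(A)_k$ \cite[Lemma 3.7]{MRW}. An element of $N^n$ has \emph{pole
order at most $L$} if it is annihilated by $v_1^L,\dots,v_{n-1}^L$.

The map $\eta$ is far from injective. For $n=3$ and $p$ odd, the following is contained in
\cite{MRW}.

\begin{example}\label{sharp}
Let $n\ge3$, $r\ge1$, $L=p^{r+n-2}$ and $1\le j\le p^r$. For
$J=(I_{n-2},v_{n-2}^j,v_{n-1}^L)$ we claim that $\eta(v_n^L)=0$.

Put $z=t_1^{p^{n-1}}-v_{n-1}^{p-1}t_1$. By (\ref{right}), the first connecting map sends
$v_n^L$ to the class of $z^L$. With $m=(p-1)p^{n-2}$, the element
\[ z'=t_1^{p^{2n-3}}-v_{n-2}^{-1}(\eta_R-\eta_L)(v_{n-1}^{m+1}) \]
is a cocycle mod $I_{n-2}$, and $z'\equiv z^{p^{n-2}}$ mod $I_{n-1}$, again by
(\ref{right}). So $z'^{\,p^r}$ is a cocycle mod $I_{n-2}$ which reduces to $z^L$ mod
$J_{n-1}$. The second connecting map therefore kills the class of $z^L$.

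As $j$ varies we obtain elements of $\ker\eta$ of pole order $L$ in $p^r$ different
positive weights of size $O(L)$. Of these weights, $p^r-p^{r-1}$ are prime to $p$.
\end{example}

\subsection{Iterated divided congruences: the invariant $f_n$}\label{iterated}

For $1\le i\le n$ choose a Landweber exact graded $A$-algebra $E_i$ of height $i$. This
means that $E_i/I_i\ne0$ and that $v_i$ is a unit in $E_i/I_i$. Put $E_0:=\Q$. The ring of
\emph{iterated divided congruences} is
\[ \D:=E_n\otimes_A\Gamma\otimes_AE_{n-1}\otimes_A\cdots\otimes_A\Gamma\otimes_AE_1 . \]
Since $\Gamma_\Q=A_\Q\otimes A_\Q$, we have $\D_\Q=E_{n,\Q}\otimes\cdots\otimes E_{1,\Q}$.
Let $\Sigma\subseteq\D_\Q$ be the subspace spanned by the pure tensors with at least one
factor equal to $1$.

For a comodule $M$, let $\Eh_iM:=\Gamma\otimes_AE_i\otimes_AM$ be the extended comodule on
$E_i\otimes_AM$, and let $u:M\to\Eh_iM$ be the natural map. The functor $\Eh_i$ is exact,
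and $\HH^*(\Eh_iM)=\HH^0(\Eh_iM)=E_i\otimes_AM$. Define
\[ C_0:=A,\qquad C_{i+1}:=\mathrm{coker}(u:C_i\to\Eh_iC_i). \]

\begin{prop}\label{fn}
For $0\le i\le n$ the sequence
\begin{equation}\label{res}
0\longrightarrow C_i\longrightarrow\Eh_iC_i\longrightarrow C_{i+1}\longrightarrow0
\end{equation}
is exact. These sequences define an injective homomorphism
\[ f_n:\HH^n(A)\hookrightarrow\D_\Q/(\D+\Sigma). \]
\end{prop}

\begin{proof}
A comodule $M$ with $E_i\otimes_AM=0$ is $I_{i+1}$-power torsion \cite{JY}, \cite{HS}. This
applies to the kernel of $u:C_i\to\Eh_iC_i$, because $E_i\otimes_Au$ is split injective.

Assume that (\ref{res}) is exact for all indices $j<i$. For such $j$, the invariant ideal
$I_{i+1}$ generates the unit ideal of the ring $\Gamma\otimes_AE_j$, over which $\Eh_jC_j$
is a module. So the local cohomology $H^*_{I_{i+1}}(\Eh_jC_j)$ vanishes, and
$H^0_{I_{i+1}}(C_i)\cong H^i_{I_{i+1}}(A)=0$. Hence $u$ is injective on $C_i$.

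The connecting maps now give
$\HH^n(A)\cong\HH^0(C_n)/\mathrm{im}(E_{n-1}\otimes_AC_{n-1})$, and the case $i=n$ gives
$\HH^0(C_n)\subseteq E_n\otimes_AC_n$. By exactness of the $\Eh_i$, the last group is the
quotient of $E_n\otimes_A\Eh_{n-1}\cdots\Eh_0A=\D_\Q$ by the images of the $n$ groups
obtained by omitting one $\Eh_i$. Omitting $\Eh_0$ gives $\D$. Omitting $\Eh_i$ with
$i\ge1$ gives the tensors whose factor in $E_i$ is $1$. Finally, the image of
$E_{n-1}\otimes_AC_{n-1}$ is that of the tensors whose factor in $E_n$ is $1$.
\end{proof}

\begin{remark}\label{laures}
Let $n=2$ and $p\geq 5$, and let $E_1$ and $E_2$ be the coefficients of $K$-theory and of
elliptic homology of level one. In each weight $\D$ is then Katz' ring of divided
congruences. The sequences (\ref{res}) are those of \cite[Section 5]{L2}, so $f_2$ is the
f-invariant up to sign.
\end{remark}

\section{Cohomological estimates}\label{estimates}

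In section \ref{size} we bound the length and the exponent of the groups $\HH^s(A/J)_k$. In
section \ref{thin} we deduce a vanishing theorem in cohomological degrees less than $n$.
Section \ref{realise} provides the spectra which will carry it over to the ANSS. The letter
$C$ denotes constants which depend only on $p$, $n$ and $\eps$ and may change from line to
line.

\subsection{The size of the Ext groups}\label{size}

\begin{prop}\label{length}
Let $J=(p^{c_0},\dots,v_{n-1}^{c_{n-1}})$ be an invariant sequence and $K\ge3$. For
$s\le n$ and $k\le K$, the length of $\HH^s(A/J)_k$ is at most $Cc_0(\log K)^C$.
\end{prop}

\begin{proof}
Call a graded vector space \emph{small} if its dimension in weight $k$ is bounded by a
polynomial in $\log(k+2)$. The long exact sequence of (\ref{ses}) bounds the length of
$\HH^s(A/J_{i+1})_k$ by the sum of the lengths of $\HH^s(A/J_i)_k$ and
$\HH^{s+1}(A/J_i)_{k-c_ie_i}$. Also, $A/p^{c_0}$ is filtered by $c_0$ copies of $A/p$. It
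is therefore enough to show that each $\HH^s(A/p)$ is small.

Let $P_0=\F_p[t_1,t_2,\dots]$ with $\Delta t_m=\sum t_i\otimes t_{m-i}^{p^i}$, and let
$P_h\subseteq P_0$ consist of the $p^h$-th powers. For $h\ge1$, the algebra
$Q_h=\F_p[q_h,q_{h+1},\dots]$ with $|q_i|=e_i$ is a $P_h$-comodule algebra via
$q_m\mapsto\sum_{i\ge h}q_i\otimes t_{m-i}^{p^i}$. Filter the cobar complex of $A/p$ by
the powers of $(v_1,v_2,\dots)$. The filtration is finite in each weight, and the
associated graded complex computes $\HH^*(P_0,Q_1)$. This is the algebraic Novikov spectral
sequence \cite[Theorem 4.4.4]{R}. So we must show that $\HH^s(P_0,Q_1)$ is small.

The quotient $G_h=P_h/\!/P_{h+1}$ is $\F_p[s_1,s_2,\dots]/(s_1^p,s_2^p,\dots)$, with
$s_i=t_i^{p^h}$ primitive. For a $P_h$-comodule $M$ we have the Cartan--Eilenberg spectral
sequence \cite[Section A1.3]{R}
\begin{equation}\label{CE}
\HH^i(P_{h+1},\HH^j(G_h,M))\Rightarrow\HH^{i+j}(P_h,M).
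\end{equation}
Only $O(\log k)$ of the $s_i$ have weight at most $k$. So the part of $\HH^j(G_h,\F_p)$ in
weights at most $k$ has total dimension $O((\log k)^j)$. Filtering it by weight and using
that $G_h$ coacts trivially on $Q_{h+1}$, we obtain for $h\ge0$:

\smallskip
$(*)$ If $\HH^i(P_{h+1},Q_{h+1})$ is small for all $i\le s$, then so is
$\HH^s(P_h,Q_{h+1})$.
\smallskip

It remains to prove that $\HH^s(P_h,Q_h)$ is small for all $h\ge1$. We use induction on
$s$. Put $q=q_h$. The coaction of $G_h$ is $q_{h+i}\mapsto q_{h+i}\otimes1+q\otimes s_i$.
Hence $\HH^*(G_h,Q_h)$ is computed by the tensor product over $\F_p[q]$ of the complexes
\[ \F_p[q,x]\xrightarrow{\ q\partial_x\ }\F_p[q,x]\xrightarrow{(q\partial_x)^{p-1}}
\F_p[q,x]\xrightarrow{\ q\partial_x\ }\cdots\qquad(x=q_{h+1},q_{h+2},\dots). \]
Each of these is the direct sum of $\F_p[q,x^p]$ in degree zero and of two-term complexes
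$\F_p[q]\to\F_p[q]$ with differential $q$ or $q^{p-1}$. Multiplication by $q^{p-1}$ is
null-homotopic on any tensor product with such a two-term factor. Thus $q^{p-1}$
annihilates $\HH^j(G_h,Q_h)$ for $j>0$, and
$\HH^0(G_h,Q_h)=\bigoplus_{0\le a<p}q^aQ_h^{\,p}$.

Put $c=s(p-1)$ and $g(K)=\max_{k\le K}\dim\HH^s(P_h,Q_h)_k$. By (\ref{CE}), the image of
$q^c$ on $\HH^s(P_h,Q_h)$ lies in the image of $\bigoplus_aq^a\HH^s(P_{h+1},Q_h^{\,p})$.
The Frobenius identifies $(P_h,Q_h)$ with $(P_{h+1},Q_h^{\,p})$ and multiplies weights by
$p$. As $p\nmid e_h$, only one $a$ contributes in each weight. The kernel of $q^c$ is a
quotient of $\HH^{s-1}(P_h,Q_h/q^c)$. This is small by $(*)$ and the induction hypothesis,
since $Q_h/q^c$ is filtered by $c$ copies of $Q_{h+1}$. Therefore
\[ g(K)\le g\big((K+ce_h)/p\big)+(\text{a polynomial in }\log K). \]
After $O(\log K)$ iterations the argument of $g$ is bounded, and the claim follows.
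\end{proof}

The next statement is the standard consequence of Adams operations, which goes back to
S.~P.~Novikov \cite{N}.

\begin{prop}\label{adams}
If $J$ is an invariant sequence and $p^\nu\nmid k$, then $p^{\nu+1}$ annihilates
$\HH^*(A/J)_k$.
\end{prop}

\begin{proof}
Put $\lambda=1+p$. On the groupoid of formal group laws represented by $(A/J,\Gamma/J)$,
consider the functor $F\mapsto\lambda^{-1}F(\lambda x,\lambda y)$. It acts on the cobar
complex by $\lambda^k$ in weight $k$. The strict isomorphisms $\lambda^{-1}[\lambda]_F(x)$
form a natural transformation from the identity to this functor, and so give a cochain
homotopy. Thus $\lambda^k-1$ annihilates $\HH^*(A/J)_k$. Its $p$-adic valuation is at most
$\nu+1$.
\end{proof}

\subsection{Vanishing outside thin sets of weights}\label{thin}

Fix an integer $\mu\ge1$. For $\rho\ge0$ and $1\le i\le n$ put
\[ x_i(\rho):=v_i^{p^{\rho+i\mu}}. \]
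For $1\le h\le n$, an \emph{$h$-module of level $\rho$} is a comodule
$M=A/(p^{c_0},\dots,v_{h-1}^{c_{h-1}})$ given by an invariant sequence with $c_0\le\mu$ and
$c_i\le p^{\rho+i\mu+1}$ for $i\geq1$. It is then of every level $\sigma\ge\rho$, and
$x_h(\rho)$ acts on it as a comodule map by (\ref{power}). We put
\[ M[\sigma]:=M/(x_h(\sigma),\dots,x_{n-1}(\sigma)). \]
This is an $n$-module of level $\sigma$, so $w_\sigma:=x_n(\sigma)$ acts on it. The weights
of the $x_i(\sigma)$ are divisible by $p^{\sigma+\mu}$.

We also fix a number $K$ and consider only levels $\sigma$ with $p^{\sigma+n\mu}\le K$. We
make two definitions.
\begin{itemize}
\item A set $S\subseteq\Z/p^\sigma$ is \emph{$\eps$-thin over $\rho$} if it has at most
$p^{C\mu}K^\eps$ elements in each residue class mod $p^\rho$. For an integer $k$ we write
$k\in S$ if its residue lies in $S$.
\item A class in $\HH^*(M[\sigma])$ is \emph{negligible} if it is annihilated by a power of
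$w_\sigma$ of weight at most $p^{C\mu}K$.
\end{itemize}
Whenever these words are used, it is part of the assertion that $C$ is independent of
$\mu$, $K$, the levels and the modules. Translates of thin sets are thin. Replacing $K$ by
$p^{C\mu}K$ only changes the constants. So a statement proved for weights at most $K$ may
be applied to weights at most $p^{C\mu}K$, and we do this without comment.

Given $\rho\le\sigma$ and $0<\eps\le1$, put $m=\lceil1/\eps\rceil$ and choose
\begin{equation}\label{grid}
\rho=\tau_0\le\tau_1\le\dots\le\tau_m=\sigma\qquad\text{with}\quad
p^{\tau_{i+1}-\tau_i}\le pK^\eps.
\end{equation}

\begin{prop}\label{count}
For $0\le i<m$ let $S_i,S_i'\subseteq\Z/p^{\tau_{i+1}}$, where $S_i$ is $2\eps$-thin over
$\rho$ and $S'_i$ is $\eps^2$-thin over $\tau_i$. Then the set of $k\in\Z/p^\sigma$ which
lie in $S_i\cup S'_i$ for every $i$ is $4\eps$-thin over $\rho$.
\end{prop}

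\begin{proof}
Fix $k$ mod $p^\rho$, and sort the elements by the largest $i$ with $k\in S_i$, where
$i=-1$ if there is none. There are at most $p^{C\mu}K^{2\eps}$ choices for $k$ mod
$p^{\tau_{i+1}}$. For each $j>i$ we have $k\in S'_j$, so the residue mod $p^{\tau_j}$
leaves at most $p^{C\mu}K^{\eps^2}$ choices for the residue mod $p^{\tau_{j+1}}$. Finally,
$m\eps^2\le2\eps$.
\end{proof}

For $S_i$ one may take the preimage of a subset of $\Z/p^{\tau_i}$ which is $\eps$-thin
over $\rho$. Since $\eps$ is arbitrary, we will ignore the factor $4$.

\begin{prop}\label{tower}
Let $h<n$, let $M$ be an $h$-module of level $\rho$, and let $\rho\le\tau\le\sigma$. Put
$x=x_h(\rho)$ and $l=p^{\tau-\rho}$. There is a set $S\subseteq\Z/p^\sigma$, with at most
$p^{C\mu}p^{\sigma-\tau}(\log K)^C$ elements in each class mod $p^\rho$, such that
\[ x^{l-1}\cdot\HH^s\big((M/x^l)[\sigma]\big)_k \]
consists of negligible classes for all $s\le n$ and all $k\le K$ with $k\notin S$.
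\end{prop}

\begin{proof}
It suffices to treat one $s$. Put $H=\HH^s((M/x^l)[\sigma])$ and
$\pi=|w_\sigma|=e_np^{\sigma+n\mu}$. Call an integer $k'\in(K,K+\pi]$ bad if
$x^{l-1}H_{k'}\neq0$, and let $S$ be the set of residues of the bad integers. If
$0\le k\le K$ and $k\notin S$, then a power of $w_\sigma$ of weight at most $K+\pi$ maps
$H_k$ to some $H_{k'}$ with $k'\in(K,K+\pi]$ not bad. This power annihilates $x^{l-1}H_k$.

Suppose that a class mod $p^\rho$ contains $B$ bad integers. As $x^lH=0$, multiplication by
$x^{l-1-i}$ maps $x^iH/x^{i+1}H$ onto $x^{l-1}H$. So for each bad $k'$ and each
$0\le i<l$, the group $x^iH/x^{i+1}H$ is non-zero in weight $k'+i|x|$. These weights lie in
$(K,K+2\pi]$ and in the given class mod $p^\rho$. Proposition \ref{length} now gives
\[ lB\le 2\pi p^{-\rho}\cdot C\mu(\log K)^C, \]
which is the required bound.
\end{proof}

\begin{theorem}\label{vanishing}
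Let $M$ be an $h$-module of level $\rho$, let $\sigma\ge\rho$ and $\eps>0$. There is a set
$S\subseteq\Z/p^\sigma$, $\eps$-thin over $\rho$, such that the image of
\[ \HH^s(M[\sigma])_k\longrightarrow\HH^s(M[\rho])_k \]
consists of negligible classes for all $s<n-h$ and all $k\le K$ with $k\notin S$.
\end{theorem}

\begin{proof}
We use descending induction on $h$, for all $\eps$ at once. For $h=n$ there is nothing to
prove. Let $h<n$, put $x=x_h(\rho)$ and choose levels as in (\ref{grid}). Fix $i$ and put
$l=p^{\tau_i-\rho}$. For $\tau=\tau_i$ and $\tau=\tau_{i+1}$ we have compatible exact
sequences
\begin{equation}\label{window}
0\longrightarrow(M/x)[\tau]\xrightarrow{\ x^{l-1}\ }(M/x^l)[\tau]\longrightarrow
(M/x^{l-1})[\tau]\longrightarrow0.
\end{equation}
Let $S_i$ be the set which Proposition \ref{tower} provides for
$\rho\le\tau_i\le\tau_{i+1}$. It is $2\eps$-thin over $\rho$. Apply the induction
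hypothesis, with $\eps^2$, to the $(h+1)$-module $M/x^{l-1}$ and the levels
$\tau_i\le\tau_{i+1}$. Let $S_i'$ be the resulting set, translated by $-(l-1)|x|$. If
$l=1$, take $S'_i$ to be empty. By Proposition \ref{count}, it is enough to treat a weight
$k$ which lies outside $S_i\cup S_i'$ for some $i$.

Let $y\in\HH^s(M[\sigma])_k$. Write $y'$ and $y''$ for its reductions to
$(M/x^l)[\tau_{i+1}]$ and to $(M/x)[\tau_{i+1}]$. The first map of (\ref{window}) sends
$y''$ to $x^{l-1}y'$, which is negligible because $k\notin S_i$. Hence $wy''=\delta z$,
where $w$ is a power of $w_{\tau_{i+1}}$ of weight at most $p^{C\mu}K$ and
\[ z\in\HH^{s-1}\big((M/x^{l-1})[\tau_{i+1}]\big) \]
has weight $k+(l-1)|x|+|w|$. Since $k\notin S'_i$ and $s-1<n-h-1$, the reduction of $z$ to
level $\tau_i$ is negligible. By naturality of $\delta$, so is the reduction of $y$ to
$(M/x)[\tau_i]$. The same then holds for its further reduction to $(M/x)[\rho]=M[\rho]$.
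\end{proof}

For $h=0$, Proposition \ref{adams} replaces Proposition \ref{tower}.

\begin{cor}\label{vanishing0}
Let $d=\nu+1$, $c+d\le\mu$ and $\rho\le\sigma$. There is a set $S\subseteq\Z/p^\sigma$,
$\eps$-thin over $\rho$, such that the image of
\[ \HH^s\big((A/p^{c+d})[\sigma]\big)_k\longrightarrow\HH^s\big((A/p^c)[\rho]\big)_k \]
consists of negligible classes for all $s<n$ and all $k\le K$ with $k\notin S$ and
$p^\nu\nmid k$.
\end{cor}

\begin{proof}
A class in the source is annihilated by $p^d$. The sequence
$0\to A/p^c\to A/p^{c+d}\to A/p^d\to0$ shows that its reduction to $(A/p^c)[\sigma]$ is
$\delta z$ for some $z\in\HH^{s-1}((A/p^d)[\sigma])_k$. Now apply Theorem \ref{vanishing}
to $A/p^d$.
\end{proof}

\subsection{Realisation by finite spectra}\label{realise}

The comodules $(A/p^c)[\sigma]$ need not be the homology of spectra. The following
substitute is used only in section \ref{homotopy}. All spectra are $p$-local.

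\begin{prop}\label{spectra}
There are an integer $\kappa\le C\mu$ and, for $2\le c\le\mu$ and $\sigma\ge0$, finite
spectra $Y_{c,\sigma}$ with a unital multiplication, which have the following properties.

a) There are comodule maps
$(A/p^c)[\sigma+\kappa]\to\BP_*Y_{c,\sigma}\to(A/p^c)[\sigma]$ preserving the unit.

b) For $c'\ge c$ and $\sigma'\ge\sigma$ there is a map $Y_{c',\sigma'}\to Y_{c,\sigma}$
preserving the unit. If $\sigma'\ge\sigma+\kappa$, it induces the composite
\[ \BP_*Y_{c',\sigma'}\to(A/p^{c'})[\sigma']\to(A/p^c)[\sigma+\kappa]\to\BP_*Y_{c,\sigma}. \]
\end{prop}

\begin{proof}
Let $F$ be the endomorphism ring of a finite spectrum of type $n$, and let $\oF$ be the
fibre of its unit. The cofibre $F_N$ of $\oF^{\wedge N}\to S^0$ is a ring spectrum, being
the limit of the rings $F^{\wedge U}$ over the non-empty $U\subseteq\{1,\dots,N\}$. For
$c\ge2$ the Moore spectrum $S^0/p^c$ has a unital multiplication \cite{Ok}, and hence so
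has $Y(c,N):=S^0/p^c\wedge F_N$.

As in \cite{MNN}, say that $Y$ has \emph{exponent} at most $N$ if
$\oF^{\wedge N}\wedge Y\to Y$ is null. Every map $W\to Y$ then vanishes on
$\oF^{\wedge N}\wedge W$. Exponents are subadditive in cofibre sequences. Since $F_N$ is
filtered with the $N$ layers $F\wedge\oF^{\wedge j}$, each $F_N\wedge W$ has exponent at
most $N$.

Put $R=\MU_{(p)}$. Then $R_*$ is a polynomial algebra over $A$ and
$R_*Y=R_*\otimes_A\BP_*Y$, so kernels and images may be compared in $R$-homology. Consider
the $R$-modules
\[ R(c,L):=R/p^c\wedge_RR/v_1^L\wedge_R\cdots\wedge_RR/v_{n-1}^L. \]
The composite $\oF\to S^0\to R(1,1)$ is zero in $K(i)$-homology for all $0\le i\le\infty$.
Indeed, the first map is zero for $i\ge n$, and the target is acyclic for $i<n$. By the
nilpotence theorem \cite[Theorem 3]{HSm}, a smash power of this composite is null. As
$R(1,1)$ has a unital multiplication \cite{St}, its exponent is finite. Now $R(c,L)$ has a
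filtration with at most $c+nL$ layers, each a finite wedge of suspensions of $R(1,1)$. So
its exponent is at most $C(c+L)$. We draw three conclusions.

(i) If $N\ge C(c+L)$, then $S^0/p^c\to R(c,L)$ extends over $Y(c,N)$. The kernel of
$A\to\BP_*Y(c,N)$ therefore lies in $(p^c,v_1^L,\dots,v_{n-1}^L)$.

(ii) For $i<n$, the element $v_i$ is nilpotent in $R_*F$. So $v_i^{CN}$ acts as zero on the
$R$-module $R\wedge Y(c,N)$, and $R/p^c\to R\wedge Y(c,N)$ extends over $R(c,CN)$.

(iii) For some $N'\le C(c+N)$, the image of $\BP_*Y(c,N')\to\BP_*Y(c,N)$ is the image of
$A$. To see this, combine (i) and (ii) to get maps
\[ Y(c,N'')\to R(c,CN)\to R\wedge Y(c,N) \]
with $N\le N''\le C(c+N)$. Their composite agrees with the canonical map on $S^0/p^c$, so
the difference factors through $\Sigma S^0/p^c\wedge\oF^{\wedge N''}$. The target has
exponent at most $N$, so the two maps agree on $Y(c,N''+N)$. It remains to note that
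$\pi_*R(c,CN)$ is generated by the unit.

Take $N_\sigma=C_1p^{\sigma+n\mu}$ and $Y_{c,\sigma}=Y(c,C_2N_\sigma)$, with constants
$C_1$ and $C_2$ large enough for (i) and (iii). Then $\BP_*Y_{c,\sigma}$ maps onto the
image of $A$ in $\BP_*Y(c,N_\sigma)$, and this image maps onto $(A/p^c)[\sigma]$. The first
map in a) exists by (ii) if $\kappa$ is large enough. Assume also that $p^\kappa\ge C_2$.
For $\sigma'\ge\sigma+\kappa$, the canonical map $Y_{c',\sigma'}\to Y_{c,\sigma}$ then
factors through $Y(c',N_{\sigma'})$. So both maps in b) factor through the image of $A$ in
$\BP_*Y(c',N_{\sigma'})$. There they agree, since both preserve the unit.
\end{proof}

\section{f-invariants and the non-triviality of Greek letter elements}\label{results}

We first evaluate $f_n$ on the Greek letter elements. We then count the weights in which
the result can be zero, and finally those in which it can be hit by a differential.

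\subsection{$f_n(\alpha^{(n)}_t)$ for all $n$ and $t$}\label{values}

We keep the notation of section \ref{iterated}. Let $a$ and $b$ be the images of $v_{n-1}$
and $v_n$ in $E_{n-1}$, and let $T$ be the image of $-t_1$ in
$\D':=E_n\otimes_A\Gamma\otimes_AE_{n-1}$. By (\ref{right}), $T$ satisfies the
Artin--Schreier equation
\begin{equation}\label{AS}
aT^{p^{n-1}}-a^pT+b\equiv v_n\mod I_{n-1}\D',
\end{equation}
where $v_n$ is taken in $E_n$.

\begin{theorem}\label{formula}
Let $J=(p^{c_0},v_1^{c_1},\dots,v_{n-1}^{c_{n-1}})$ be an invariant sequence. For
$1\le i<n$, let $y_i\in E_i$ be a homogeneous inverse of $v_i^{c_i}$ mod $J_i$.

a) If $\xi\in A$ is invariant mod $J$, then
\[ f_n(\eta\xi)=p^{-c_0}\,\xi\otimes y_{n-1}\otimes\cdots\otimes y_1. \]

b) If $c_1,\dots,c_{n-1}\le p^r$ and $p^{r+c_0-1}$ divides $t$, then
\[ f_n(\eta v_n^t)=p^{-c_0}\left((aT^{p^{n-1}}-a^pT+b)^t-b^t\right)y_{n-1}\cdots y_1. \]
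For $J=I_n$ this gives $f_n(\alpha_t^{(n)})$ for every $t\ge1$.
\end{theorem}

\begin{proof}
The $y_i$ exist because $I_i/J_i$ is nilpotent. Put $y_0=p^{-c_0}$. We construct comodule
maps $\phi_i:A/J_i\to C_i$, starting from $\phi_0=\mathrm{id}$. Let
$\psi_i:A/J_i\to\Eh_iC_i$ be the comodule map adjoint to the $A$-linear map
$z\mapsto y_i\otimes\phi_i(z)$. Passing to adjoints shows that
$\psi_i\circ v_i^{c_i}=u\circ\phi_i$. So $\phi_i$ and $\psi_i$ define a morphism from
(\ref{ses}) to (\ref{res}), and we let $\phi_{i+1}$ be its third component.

By naturality of the connecting maps, $f_n(\eta\xi)$ is represented by
$\phi_n(\xi)=\xi\phi_n(1)$. As $1$ is primitive, $\phi_{i+1}(1)$ is the class of
$1\otimes y_i\otimes\phi_i(1)$. This proves a).

For $\xi=v_n^t$, this representative is the image of
$v_n^ty_{n-1}\otimes\phi_{n-1}(1)\in\D'\otimes_AC_{n-1}$. The invariant ideal $J_{n-1}$
annihilates $\phi_{n-1}(1)$. By (\ref{AS}) and (\ref{power}), we may therefore replace
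$v_n^t$ by $(aT^{p^{n-1}}-a^pT+b)^t$. The term with $b^t$ lies in $\Sigma$.
\end{proof}

\begin{remark}
In the situation of Remark \ref{laures} we have $T=(v_1-a)/p$. On setting the Bott element
equal to $1$ we get $a\equiv1$ mod $p$. Up to sign, part b) then reduces to the formula of
\cite{HN} for $f(\beta_t)$, and part a) to the formula of \cite{BL}.
\end{remark}

\subsection{The weights in which $f_n$ can vanish}\label{nonzero}

We return to the notation of section \ref{thin}. Fix $\nu\ge1$ and $\rho\geq0$, and put
\[ d=\nu+1,\qquad\mu=nd,\qquad J=(p^d,x_1(\rho),\dots,x_{n-1}(\rho)),\qquad M_h=A/J_h. \]
For $\sigma\ge\rho$, the connecting maps of (\ref{ses}) followed by reduction define
\begin{align*}
\eta_h^\sigma&:\HH^0(A/J)\to\HH^{n-h}(M_h)\to\HH^{n-h}(M_h[\sigma])\qquad(1\le h\le n),\\
\eta_0^\sigma&:\HH^0(A/J)\to\HH^n(A)\to\HH^n\big((A/p^d)[\sigma]\big).
\end{align*}
For $h<n$ we have $\eta_h^\sigma=\delta\circ\eta_{h+1}^\sigma$. Here $\delta$ is the
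connecting map of the first sequence below if $h\ge1$, with $x=x_h(\rho)$, and of the
second one with $c=d$ if $h=0$:
\begin{equation}\label{two}
\begin{gathered}
0\longrightarrow M_h[\sigma]\xrightarrow{\ x\ }\big(M_h/x\,x_h(\sigma)\big)[\sigma]
\longrightarrow M_{h+1}[\sigma]\longrightarrow0,\\
0\longrightarrow(A/p^c)[\sigma]\xrightarrow{\ p^d\ }(A/p^{c+d})[\sigma]
\longrightarrow M_1[\sigma]\longrightarrow0.
\end{gathered}
\end{equation}
All terms are $n$-modules of level $\sigma$, provided that $c+d\le\mu$. Hence the maps
$\eta^\sigma_h$ commute with $w_\sigma$, and so does
$\HH^0(A/J)\to\HH^n((A/p^c)[\sigma])$. Note also that $w_\sigma$ is injective on
$\HH^0(A/J)$, and that all these maps preserve weights mod $p^\nu$.

\begin{prop}\label{detect}
Let $0\le h\le n$, $\sigma\ge\rho$ and $\eps>0$. There is a set $S\subseteq\Z/p^\sigma$,
$\eps$-thin over $\rho$, such that $\eta^\sigma_h$ is injective on $\HH^0(A/J)_k$ for all
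$k\le K$ with $k\notin S$ and $p^\nu\nmid k$.
\end{prop}

\begin{proof}
We use descending induction on $h$. The map $\eta_n^\sigma$ is the identity. Let $h<n$,
choose levels as in (\ref{grid}), and suppose that $\eta_h^\sigma(\xi)=0$ for some $\xi$ of
weight $k$. By (\ref{two}), the class $\eta^\sigma_{h+1}(\xi)$ is the reduction of a class
$y$. It lies in $\HH^{n-h-1}(M_h[\sigma])$ if $h\ge1$, and in
$\HH^{n-1}((A/p^{2d})[\sigma])$ if $h=0$.

Apply Theorem \ref{vanishing}, or Corollary \ref{vanishing0} if $h=0$, to the levels
$\tau_i\le\tau_{i+1}$. After a translation we obtain a set
$S_i'\subseteq\Z/p^{\tau_{i+1}}$, $\eps^2$-thin over $\tau_i$, with the following property.
If $k\notin S_i'$, then the reduction of $y$ to $M_h[\tau_i]$, or to $(A/p^d)[\tau_i]$ if
$h=0$, is negligible. This reduction maps to $\eta_{h+1}^{\tau_i}(\xi)$. So
\[ \eta_{h+1}^{\tau_i}(w\xi)=0 \]
for a power $w$ of $w_{\tau_i}$ of weight at most $p^{C\mu}K$.

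Let $S_i$ be the preimage in $\Z/p^{\tau_{i+1}}$ of the set which the induction hypothesis
provides at level $\tau_i$. The weight of $w\xi$ is congruent to $k$ mod $p^{\tau_i}$ and
mod $p^\nu$. So if also $k\notin S_i$, then $w\xi=0$ and hence $\xi=0$. We conclude by
Proposition \ref{count}.
\end{proof}

\begin{theorem}\label{main}
Let $p$ be any prime, $n\ge2$ and $\eps>0$. There is a constant $C$ such that the following
holds for all $\nu,L,X\ge1$. Among the weights $1\le k\le X$ with $p^\nu\nmid k$, there are
at most
\[ p^{C\nu}LX^\eps \]
in which some non-zero $\xi\in\HH^0(N^n)_k$ of pole order at most $L$ satisfies
$f_n(\eta\xi)=0$.
\end{theorem}

\begin{proof}
We may assume that $L\le X$. Let $\rho$ and $\sigma$ be minimal with $p^\rho\ge L$ and
$p^\sigma\ge X$. The element $\xi$ comes from $\HH^0(A/J')$ for some invariant sequence
$J'$ with $p^\nu$ dividing $|J'|$. So $p^d\xi=0$ by Proposition \ref{adams}. Hence $J$
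annihilates $\xi$, that is, $\xi\in\HH^0(A/J)_{k+|J|}$.

Take $K=Cp^{\sigma+n\mu}\ge X+|J|$. Since $f_n$ is injective we have $\eta\xi=0$. So
$k+|J|$ lies in the set $S$ of Proposition \ref{detect} for $h=0$. This set has at most
$p^\rho p^{C\mu}K^\eps$ elements, and the weights $1\le k\le X$ are distinct mod
$p^\sigma$.
\end{proof}

By Example \ref{sharp}, for $n\ge3$, $L\ge p^{n-1}$ and $X\ge CL$, the number of such
weights is at least $L/C$.

\begin{cor}\label{letters}
Let $p$ be any prime and $n\ge2$. Let $Z$ be the set of $t\ge1$ with
$f_n(\alpha_t^{(n)})=0$, or equivalently with $\alpha_t^{(n)}=0$.

a) Fix $\nu\geq1$ and $\eps>0$. Outside the residue class mod $p^\nu$ defined by
$te_n\equiv e_1+\dots+e_{n-1}$, the set $Z$ has $O(X^\eps)$ elements up to $X$. For $\nu=1$
this class is $t\equiv n-1$.

b) For some $\delta>0$, the whole set $Z$ has $O(X^{1-\delta})$ elements up to $X$.

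c) If $g$ is a non-constant integral polynomial, then the set of $m\geq1$ with $g(m)\in Z$
has density zero.
\end{cor}

\begin{proof}
The weight of $\alpha_t^{(n)}$ is $k(t)=te_n-e_1-\dots-e_{n-1}$, so a) is the case $L=1$ of
Theorem \ref{main}. With $\eps=1/2$, the theorem bounds the number in b) by
$O(p^{C\nu}X^{1/2}+Xp^{-\nu})$ uniformly in $\nu$. Now take $p^\nu$ close to
$X^{1/(2C+2)}$. For c), apply a) with $\eps<1/\deg g$. The density of the $m$ with
$p^\nu\mid k(g(m))$ tends to zero as $\nu$ grows, because $k\circ g$ has only finitely many
$p$-adic zeros.
\end{proof}

\subsection{Periodic families in stable homotopy}\label{homotopy}

The elements counted above are just as rarely the targets of differentials.

\begin{theorem}\label{boundary}
Let $p$ be any prime, $n\ge2$ and $\eps>0$. There is a constant $C$ such that the following
holds for all $\nu,L,X\ge1$. Consider the weights $1\le k\le X$ for which $p^\nu$ divides
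none of $k,k-1,\dots,k-n$. In at most $p^{C\nu}LX^\eps$ of them is there a non-zero
$\xi\in\HH^0(N^n)_k$ of pole order at most $L$ such that $\eta\xi$ is zero or a boundary in
the ANSS.
\end{theorem}

\begin{proof}
We keep the notation of section \ref{nonzero}. For a spectrum $Y$ under $S^0$, let
$B_r(Y)$ be the subgroup of the $n$-line of its $E_2$-term which is killed by
$d_2,\dots,d_r$. Thus $B_1(Y)=0$, and $B_n(Y)$ contains all boundaries. We prove the
following for $1\le r\le n$ by induction on $r$.

\smallskip
$(**)$ For all $\sigma\ge\rho$ and $\eps>0$ there is a set $S\subseteq\Z/p^\sigma$,
$\eps$-thin over $\rho$, with the following property. If $k\le K$, $k\notin S$ and $p^\nu$
divides none of $k,\dots,k-n$, then no non-zero $\xi\in\HH^0(A/J)_k$ satisfies
$\eta\xi\in B_r(Y_{rd,\sigma})$.
\smallskip

The case $r=n$ implies the theorem, by the count in the proof of Theorem \ref{main}. The
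case $r=1$ follows from Propositions \ref{detect} and \ref{spectra} a).

We need a remark on the ANSS of $Y_{c,\tau}$. By Proposition \ref{spectra} a), the element
$w_{\tau+\kappa}$ defines a class on its $0$-line, and $p^\mu$ annihilates its $E_2$-term.
The spectral sequence is multiplicative \cite[Theorem 2.3.3]{R}. For a power $w$ of
$w_{\tau+\kappa}$, the left and right products with $w$ both equal scalar multiplication.
So if $w$ survives to the $j$-th page, then $d_j(w^{p^\mu})=p^\mu w^{p^\mu-1}d_j(w)=0$. It
follows that multiplication by $w_{\tau+\kappa+n\mu}$ commutes with $d_2,\dots,d_n$.

Now let $r\ge2$ and choose levels as in (\ref{grid}). Suppose that $\eta\xi=d_r(y)$ on the
$r$-th page for $Y_{rd,\sigma}$, where $y$ is a class on the $(n-r)$-line of the $E_2$-term
which survives to that page. Put $Y_i=Y_{(r-1)d,\tau_i}$. If $\tau_{i+1}<\tau_i+\kappa$,
let $S'_i$ be all of $\Z/p^{\tau_{i+1}}$. This set is $\eps^2$-thin over $\tau_i$.

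Otherwise, by Proposition \ref{spectra} b), the map on $E_2$-terms induced by
$Y_{rd,\sigma}\to Y_{rd,\tau_{i+1}}\to Y_i$ factors through
\[ \HH^{n-r}\big((A/p^{rd})[\tau_{i+1}]\big)\longrightarrow
\HH^{n-r}\big((A/p^{(r-1)d})[\tau_i+\kappa]\big). \]
If $r$ is even, then $y$ has odd internal degree and maps to zero. If $r$ is odd, then $y$
has weight $k-|J|-(r-1)/2$, which is not divisible by $p^\nu$. So Corollary
\ref{vanishing0} provides a set $S_i'$ with the following property. If $k\notin S_i'$, then
the image of $y$ for $Y_i$ is annihilated by a power $w$ of $w_{\tau_i+\kappa+n\mu}$ of
weight at most $p^{C\mu}K$. This set is $\eps^2$-thin over $\tau_i+\kappa$, and hence over
$\tau_i$.

For such $k$ we obtain
\[ \eta(w\xi)=w\cdot\eta\xi=d_r(wy)=0 \]
on the $r$-th page for $Y_i$. In other words, $\eta(w\xi)\in B_{r-1}(Y_i)$. Let $S_i$ be
the preimage in $\Z/p^{\tau_{i+1}}$ of the set which $(**)$ provides for $r-1$ at level
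$\tau_i$. If also $k\notin S_i$, then $w\xi=0$ and hence $\xi=0$. Proposition \ref{count}
completes the induction.
\end{proof}

Finally, let $S^0/J$ be a generalised Moore spectrum, where $J$ is now any invariant
sequence of length $n$ realised by iterated cofibres of self maps. Let $v$ be a self map of
$S^0/J$ which induces $v_n^c$, with $c\geq1$. Such data exist for all $p$ and $n$ by the
periodicity theorem \cite{HSm}. The inclusion of the bottom cell, followed by $v^t$ and the
projection to the top cell, defines $\theta_t\in\pi_*(S^0)$. By the geometric boundary
theorem \cite[Theorem 2.3.4]{R}, $\theta_t$ is represented on the $n$-line by
$\pm\eta(v_n^{ct})$, whose invariant is given by Theorem \ref{formula}.

\begin{cor}\label{families}
Assume that $c$ is divisible by a power of $p$ larger than $|J|+n$, as can be arranged by
iterating $v$. Then for every $\eps>0$, all but $O(X^\eps)$ of the elements
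$\theta_1,\dots,\theta_X$ are non-zero and have Adams--Novikov filtration exactly $n$.
\end{cor}

\begin{proof}
Let $p^\nu$ be this power. The weight of $\eta(v_n^{ct})$ is
$k=cte_n-|J|\equiv-|J|$ mod $p^\nu$. So $p^\nu$ divides none of $k,\dots,k-n$, and Theorem
\ref{boundary} applies.
\end{proof}

\end{document}
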